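\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bg}{{\bar g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[Stability of the AdS soliton]{Global nonlinear stability of the AdS soliton with reflecting boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
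We prove that the Horowitz--Myers AdS soliton with at least three noncompact spatial directions on its boundary is a globally stable solution of the vacuum Einstein equations with negative cosmological constant. The conformal metric at infinity is held fixed, and the perturbations are small and spatially decaying, with no symmetry. In a suitable gauge, the equations become a quasilinear wave equation in a homogeneous waveguide whose cross-sectional operator is singular at the boundary. We show that this operator is strictly positive. After an expansion in its eigenfunctions, every mode solves a Klein-Gordon equation, and this gives integrable decay.
\end{abstract}
\maketitle

\section{Introduction}

Our aim is to prove global existence and decay for the vacuum Einstein equations near the AdS soliton, with reflecting conditions at conformal infinity. The method comes from the work of Metcalfe and Stewart \cite{MS} on waveguides and from its predecessors \cite{LR,MSS}. One expands in eigenfunctions of the base, applies a Klein-Gordon estimate to each mode, and uses the equation to exchange powers of the eigenvalues for derivatives along the waveguide. We shall see that the conformal compactification of the soliton can be treated as a waveguide with no zero mode.

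We first describe the background. Fix integers $n\ge3$ and $\ell\ge0$, and set $m=n+\ell+1\ge4$. In spacetime dimension $m+2$, we study
\begin{equation}\label{einstein}
\Ric(G)=-(m+1)G.
\end{equation}
Let $\Sigma$ be the disc with coordinates $0<z\le1$, $\theta\in\R/\frac{4\pi}{m+1}\mathbb Z$, and metric
$$g_\Sigma=f^{-1}dz^2+f\,d\theta^2,\qquad f=1-z^{m+1}.$$
Its center is $z=1$, where $g_\Sigma$ and $z$ are smooth. Let $(Y,g_Y)$ be the product of $\Sigma$ with a flat torus $\mathbb T^\ell$. It is the interior of a compact manifold $\bar Y$ with boundary $\{z=0\}$. The AdS soliton \cite{W,HM} is the solution
$$\bar G=z^{-2}\bg,\qquad \bg=-dt^2+dx^2+g_Y,\qquad (t,x,y)\in\R\times\R^n\times Y,$$
of \eqref{einstein}. The case $n=3$, $\ell=1$ is the seven-dimensional spacetime in Witten's model of confinement \cite{W}.

We look for solutions $G=z^{-2}g$, $g=\bg+h$, with $h\to0$ as $z\to0$. This fixes the conformal metric at infinity and is the Dirichlet, or reflecting, boundary condition. We set
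\begin{equation}\label{gauge}
E(g)=\Ric(G)+(m+1)G,\qquad W(g)^I=g^{JK}C^I_{JK}+m(g^{IJ}-\bg^{IJ})X_J.
\end{equation}
Here $X=dz/z$, and $C$ is the Levi-Civita connection of $g$ minus that of $\bg$. The vector field $W(g)$ will fix the gauge.

Let $D=(\partial,\nabla)$ be the connection of $\bg$, where $\partial=\partial_{t,x}$ and $\nabla$ acts on $Y$. Tensors are measured with $\bg+2dt^2$. All integrals over $Y$ use the measure $z^{-m}d\mathrm{vol}_Y$, and $\|\cdot\|$ is the resulting norm of $L^2(\R^n\times Y)$. We use the operators
$$\{\Gamma\}=\{\partial_t,\ \partial_{i},\ x_i\partial_j-x_j\partial_i,\ \Omega_{0i}=x_i\partial_t+t\partial_i\},\qquad \{Z\}=\{\Gamma\}\cup\{z\nabla\},$$
where the $\Gamma$ act on Cartesian components. We write
$$u'=(Du,u/z),\quad |u|_k=\sum_{|\alpha|\le k}|Z^\alpha u|,\quad \|u\|_k=\bigl\||u|_k\bigr\|,\quad \rho=(1+t^2+|x|^2)^{1/2}.$$
Let $\cS$ be the class of smooth $u$ for which $\|\la x\ra^ku'(t)\|_k$ is locally bounded in $t$ for every $k$, where $\la x\ra=(1+|x|^2)^{1/2}$.

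The Cauchy data must satisfy the constraint equations, as well as compatibility conditions at the boundary. We state these together. We assume that the data are those induced on $\{t=0\}$ by a metric $G_0=z^{-2}g_0$, $g_0=\bg+h_0$, which is defined for $|t|\le1$ and is a formal solution to order $N$:
\begin{equation}\label{compat}
\partial_t^jE(g_0)|_{t=0}=0,\qquad 0\le j<N.
\end{equation}
This is necessary for the existence of a regular local solution. The smallness assumption is
\begin{equation}\label{small}
\sup_{|t|\le1}\Bigl(\|\la x\ra^{N+2}h_0'\|_{N+1}+\|\la x\ra^{N+2}W(g_0)'\|_N+\|\la x\ra^{N+2}E(g_0)\|_N\Bigr)\le\eps.
\end{equation}
It holds if $\sup_t\|\la x\ra^{N+2}z^{-2}h_0\|_{N+2}$ is small enough, so it allows the Fefferman--Graham behavior $h_0=O(z^{m+1})$. No gauge condition is imposed on $g_0$. We fix $\eta\in C_0^\infty((-1,1))$ with $\eta(t)=1$ for $|t|\le1/2$, and we set $M=\lfloor N/2\rfloor+1$.

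Our main result is the following.

\begin{theorem}\label{thm1}
Let $n\ge3$, $\ell\ge0$, and $N\ge6n+2\ell+24$. There are constants $\eps_0,C>0$ so that if \eqref{compat} and \eqref{small} hold with $\eps<\eps_0$, then \eqref{einstein} has a solution $G=z^{-2}(\bg+h)$ on all of $\R\times\R^n\times Y$ with $(h,\partial_th)=(h_0,\partial_th_0)$ at $t=0$ and
\begin{equation}\label{bounds}
\|h'(t)\|_N\le C\eps,\qquad |h'|_M\le C\eps\,z\,\rho^{-3/2}.
\end{equation}
In particular, $|h|\le C\eps z^2\rho^{-3/2}$. The metric $G$ is timelike and null geodesically complete. It satisfies $W(g)=\eta W(g_0)$ and is the only solution in this gauge with these data and bounds. If $G_0$ is itself a solution, then $G=G_0$ for $|t|\le1/2$.
\end{theorem}

The proof also shows that $h$ scatters in the energy norm as $t\to\pm\infty$. Conversely, one can prescribe the behavior at $t=-\infty$.

\begin{theorem}\label{thm2}
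Let $n,\ell,N$ be as above. Suppose that $v\in\cS$ solves the linearizations at $\bg$ of $E=0$ and $W=0$, and that $\|v'(0)\|_{N+1}\le\eps$ with $\eps$ sufficiently small. Then \eqref{einstein} has a global solution which satisfies $W(g)=0$, \eqref{bounds}, and
\begin{equation}\label{waveop}
\|(h-v)'(t)\|_N\le C\eps^2\int_{-\infty}^t\la s\ra^{-3/2}\,ds.
\end{equation}
Moreover, $\|\la x\ra^kh'(t)\|_{N-k}\le C\eps$ for $|t|\le1$ and $0\le k\le N$.
\end{theorem}

With $2N+3$ in place of $N$, Theorem \ref{thm2} produces data satisfying \eqref{compat} and \eqref{small} that are tangent to any such $v$. At the end of the paper, we give an infinite-dimensional family of $v$ that are not pure gauge.

We do not treat $n\le2$, and so the five-dimensional soliton remains open. There the Klein-Gordon decay is not integrable, and the Hardy inequality that we use becomes critical. We also make no claim when the $x$ directions are compactified.

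Horowitz and Myers \cite{HM} conjectured that the soliton minimizes energy and supported this with a perturbative calculation. Brendle and Hung \cite{BH} proved the Riemannian form of the conjecture in dimensions up to seven. Normal modes of the linearized equations were computed in \cite{CM,BMT}, and nonlinear solutions with translation symmetry were studied numerically in \cite{CLT,GIM}. To our knowledge, no global existence theorem for the Einstein equations near the soliton was previously available, even in a symmetry class.

For general asymptotically AdS data, local existence is due to Friedrich \cite{F} and to Enciso and Kamran \cite{EK}. With reflecting conditions, AdS space itself is conjectured to be unstable \cite{DH,BR}, and Moschidis \cite{Mo} proved this for the Einstein--massless Vlasov system. Dias, Horowitz, Marolf, and Santos \cite{DHMS} argued that many other asymptotically AdS solutions should be stable. Holzegel and Smulevici \cite{HS} proved stability of Schwarzschild--AdS for the Einstein--Klein-Gordon system in spherical symmetry, while Kehle and Moschidis \cite{KM} found weak turbulence for a scalar model on that background. With zero cosmological constant, stability of products of Minkowski space and a compact manifold was proved in \cite{ABWY} for special holonomy and $n\ge9$, and in \cite{HSW} for a circle and $n=3$. Those spacetimes are unwarped and have no timelike boundary.

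The main new points here are the following. In the usual wave gauge for $G$, the warping couples the components of $h$ through terms $z^{-1}\partial h$. The gauge \eqref{gauge} removes these terms and leaves $\partial_t^2-\Delta_x+L$, where $L$ is symmetric for a positive inner product. It is a nonlinear relative of the 't~Hooft--Feynman gauges used for warped models in physics \cite{Lim}. Next, an explicit Hardy inequality shows that $L$ is strictly positive on all tensors. Finally, fields of finite energy vanish at $z=0$ fast enough that the nonlinear terms are quadratic in $h'$ and $zDh'$, so the iteration of \cite{MS} can be carried out.

Section 2 derives the reduced equations. Section 3 proves a fixed-time decay estimate for the Klein-Gordon equation, and Section 4 transfers it to the soliton. Section 5 contains the energy estimates, linear existence, and the propagation of the gauge. Both theorems are proved in Section 6.

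\section{The reduced Einstein equations}

From now on, $\Box=\partial_t^2-\Delta_x$ and $\Delta_Y=z^m\dv(z^{-m}\nabla\,\cdot\,)$. We write $A\lesssim B$ for $A\le CB$. A smooth function of $y$ always means one that is smooth on $\bar Y$.

The conformal transformation law for the Ricci tensor gives
\begin{equation}\label{E}
E(g)=\Ric(g)+\frac mz\Hess_gz+\Bigl(\frac1z\tr_g\Hess_gz+(m+1)(z^{-2}-g^{IJ}X_IX_J)\Bigr)g.
\end{equation}
For $\bg$, we have $|X|^2=f/z^2$, $\Hess z=-\frac{m+1}2z^mg_\Sigma$, and $\Ric=\kappa g_\Sigma$ with $\kappa=\frac12m(m+1)z^{m-1}$. Hence the coefficient of $g$ in \eqref{E} vanishes at $\bg$, and
\begin{equation}\label{background}
\Ric+\frac mz\Hess z=\Ric+m\,DX+m\,X\otimes X=0.
\end{equation}
In particular, $E(\bg)=0$.

For a vector field $\xi$ and a symmetric tensor $T$, let
$$\cK_g\xi=\tfrac12\mathcal L_\xi g-X(\xi)g,\qquad \cB_gT=\dv_gT-\tfrac12d\tr_gT-m\,T(X^\sharp,\cdot).$$
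Then $\cK_g\xi=\frac12z^2\mathcal L_\xi G$ and $z^2\cB_gT=\dv_GT-\frac12d\tr_GT$. The Bianchi identity therefore reads $\cB_gE(g)=0$. We omit the subscript when $g=\bg$, and we use $\bg$ to identify vectors with covectors. The linearization of $W$ at $\bg$ is $\cB$. Let $hX=h(X,\cdot)$ and $(\Rm h)_{IJ}=R_{IKJL}h^{KL}$, with the sign convention $\Rm\bg=\Ric$.

\begin{proposition}\label{reduced}
If $g=\bg+h$ and $|h|$ is small, then
\begin{equation}\label{red}
2\bigl(E(g)-\cK_gW(g)\bigr)=Ph-\cN(h),\qquad P=\Box+L,\quad L=-\Delta_Y-V,
\end{equation}
where
\begin{gather}
Vh=2\Rm h+2m\sym(X\otimes hX)-2\psi\,\bg,\qquad \psi=\tfrac1m\Ric^{IJ}h_{IJ}+h(X,X),\label{V}\\
\cN(h)=\gamma^{IJ}(h)D_ID_Jh+q_0(y,h)(h',h'),\qquad\gamma^{IJ}(h)=g^{IJ}-\bg^{IJ}.\label{N}
\end{gather}
Here $q_0$ is a tensor-valued quadratic form depending smoothly on $(y,h)$.
\end{proposition}

\begin{proof}
By the standard DeTurck computation, the second order part of the left side of \eqref{red} is $-g^{IJ}D_ID_Jh$. By \eqref{gauge} and \eqref{E}, the remaining terms have the form
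$$z^{-2}\Phi_0(y,h)+z^{-1}\Phi_1(y,h)Dh+\Phi_2(y,h)(Dh,Dh)$$
with smooth $\Phi_i$ and $\Phi_0(y,0)=0$. Taylor's theorem gives \eqref{N}, and it remains to find the linear part.

Let $\beta=\dv h-\frac12d\tr h=\cB h+m\,hX$. The linearization of $\Ric(g)$ is
$$-\tfrac12D^ID_Ih-\Rm h+\sym(\Ric\circ h)+\sym D\beta.$$
That of $mz^{-1}\Hess_gz$ is $-\frac m2(D_Ih_{JK}+D_Jh_{IK}-D_Kh_{IJ})X^K$. By \eqref{background}, this equals
$$\tfrac m2D_Xh-m\sym D(hX)-\sym(\Ric\circ h)-m\sym(X\otimes hX).$$
That of the coefficient of $g$ in \eqref{E} is
$$\tfrac1m\Ric^{IJ}h_{IJ}-X(\beta)+(m+1)h(X,X)=\psi-X(\cB h).$$
Adding these, we find that the linearization of $E$ is $\frac12Ph+\cK\cB h$.
\end{proof}

We next examine $V$. Let Greek indices run over the $m$ flat directions $\R^{1+n}\times\mathbb T^\ell$, in orthonormal coordinates, and let $a,b$ refer to $\Sigma$. Write $h^\Sigma=(h_{ab})$ and $\tau=\tr h^\Sigma$. We define a positive definite, parallel inner product on symmetric tensors by
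\begin{equation}\label{inner}
\la h,h\ra=\sum_{\mu,\nu}\Bigl(h_{\mu\nu}+\frac{\tau\,\bg_{\mu\nu}}{m-2}\Bigr)^2+\sum_\mu g_\Sigma^{ab}h_{\mu a}h_{\mu b}+|h^\Sigma|^2+\frac{\tau^2}{m-2}.
\end{equation}
The shift in the first term is the usual one in Kaluza--Klein reduction.

\begin{lemma}\label{potential}
The map $V$ is symmetric for \eqref{inner}, and
\begin{equation}\label{Vbound}
\la Vh,h\ra\le z^{-2}\bigl(2(m-1)f+(m-2)(m+1)(1-f)\bigr)\la h,h\ra.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{V}, we have $(Vh)_{\mu\nu}=-2\psi\bg_{\mu\nu}$, $(Vh)_{\mu a}=m(hX)_\mu X_a$, and $\tr(Vh)^\Sigma=2(m-2)\psi$. Thus, $\psi$ cancels from $\la Vh,\tilde h\ra$, leaving the symmetric expression
$$\la Vh,\tilde h\ra=m\sum_\mu(hX)_\mu(\tilde hX)_\mu+2(\Rm h)^{ab}\tilde h_{ab}+2m\,g_\Sigma(h^\Sigma X,\tilde h^\Sigma X).$$
Take $\tilde h=h$. The first sum is at most $mfz^{-2}$ times the second sum in \eqref{inner}, and $m\le2(m-1)$.

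Let $T\pm U$ be the eigenvalues of $h^\Sigma$. The last two terms of \eqref{inner} add up to $\Lambda=2U^2+\frac{2m}{m-2}T^2$. Since $\Rm h=\kappa(\tau g_\Sigma-h^\Sigma)$,
$$2(\Rm h)^{ab}h_{ab}=4\kappa(T^2-U^2)\le(m-2)(m+1)z^{m-1}\Lambda.$$
By the Schwarz inequality,
$$2m|h^\Sigma X|^2\le2mfz^{-2}(|T|+|U|)^2\le2(m-1)fz^{-2}\Lambda.$$
As $z^{m-1}=z^{-2}(1-f)$, this proves \eqref{Vbound}.
\end{proof}

We shall also need the equation that propagates the gauge. On vector fields, let
$$P_1=\Box+L_1,\qquad L_1\xi=-\Delta_Y\xi-mX(\xi)X.$$

\begin{lemma}\label{bianchi}
If $E(g)=\cK_g\xi$, then
\begin{equation}\label{xi}
P_1\xi=\gamma^{IJ}(h)D_ID_J\xi+\Phi(y,h',zDh')\,\xi',
\end{equation}
where $\Phi$ is smooth and $\Phi(y,0,0)=0$.
\end{lemma}

\begin{proof}
We have $\cB_g\cK_g\xi=0$. Let $D^g$ be the connection of $g$, and use $g$ to move indices. Commuting derivatives gives
$$2\cB_g\cK_g\xi=\tr_g(D^g)^2\xi-mD^g_X\xi+\bigl(\Ric(g)+mD^gX+2mX\otimes X\bigr)\xi.$$
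When $h=0$, this is $-P_1\xi$ by \eqref{background}. Apart from $\gamma^{IJ}D_ID_J\xi$, the other terms are smooth functions of $(y,h)$ times $h'D\xi$, $z^{-1}h'\xi$, $(Dh)^2\xi$, or $(D^2h)\xi$. Writing $\xi=z(\xi/z)$ gives \eqref{xi}.
\end{proof}

\section{Linear decay estimates in $\R\times\R^n$}

We use two standard inequalities. The first is the weighted Sobolev estimate
\begin{equation}\label{wsob}
\la x\ra^{(n-1)/2}|\phi(x)|\lesssim\sum_{|\alpha|\le n}\|\Gamma^\alpha\phi\|_{L^2(\{\tilde x\,:\,||\tilde x|-|x||\le1\})}.
\end{equation}
It involves only spatial translations and rotations, and it holds for functions with values in a Hilbert space. The second is the dispersive estimate (see \cite[\S7.2]{H})
\begin{equation}\label{disp}
\|e^{-it\omega}\phi\|_{L^\infty}\lesssim\la t\ra^{-n/2}\|\phi\|_{W^{n+2,1}},\qquad\omega=(1-\Delta_x)^{1/2}.
\end{equation}

The next result is a fixed-time variant of estimates of Georgiev \cite{G} and H\"ormander \cite{H}. Its proof relates boosts to weights on the profile, as in Hayashi and Naumkin \cite{HN}.

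\begin{proposition}\label{kg}
Let $n\ge3$ and $\lambda\ge\lambda_1>0$. Suppose that $v$ is real and smooth, that all of its derivatives decay rapidly in $x$, and that $(\Box+\lambda^2)v=F$. Then
\begin{equation}\label{kgdecay}
\rho^{3/2}|v(t,x)|\lesssim\lambda^{n/2}\sum_{|\alpha|\le n+6}\Bigl(\|\Gamma^\alpha v(t)\|_{L^2}+\la t\ra^{1/2}\|\la x\ra\Gamma^\alpha F(t)\|_{L^2}\Bigr),
\end{equation}
with a constant that depends only on $n$ and $\lambda_1$.
\end{proposition}

\begin{proof}
Considering $v(t/\lambda,x/\lambda)$ reduces us to $\lambda=1$. Fix $t$, and let
$$B=\sum_{|\alpha|\le n+6}\|\la x\ra\Gamma^\alpha F(t)\|_{L^2},\qquad A=B+\sum_{|\alpha|\le n+6}\|\Gamma^\alpha v(t)\|_{L^2}.$$

\emph{Case 1} ($|x|\le3\la t\ra$). Let $\phi[v]=e^{it\omega}(\partial_t-i\omega)v$ and $s=n+2$. Using $[x_k,\omega]=\omega^{-1}\partial_k$ and $\partial_t^2v=F-\omega^2v$, one finds that
\begin{equation}\label{profile}
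x_k\phi[v]=i\omega^{-1}\phi[\Omega_{0k}v]-i\omega^{-1}e^{it\omega}(x_kF)=:U_k+R_k.
\end{equation}
We have $\|\phi[v]\|_{H^s}\lesssim A$ and $\|R_k\|_{H^s}\lesssim B$. Applying \eqref{profile} to $\Omega_{0k}v$ gives $\|x_kU_k\|_{H^s}\lesssim A$. Now write
$$\phi=\phi[v]=\la x\ra^{-2}(\phi+x\cdot U)+\la x\ra^{-2}x\cdot R.$$
Let $\chi$ be a cutoff at scale $\la t\ra$ which equals $1$ for $|x|\le\la t\ra$ and vanishes for $|x|\ge2\la t\ra$. By the Schwarz inequality and $n\ge3$,
\begin{align*}
\|\chi\phi\|_{W^{s,1}}&\lesssim\la t\ra^{(n-3)/2}A+\la t\ra^{(n-2)/2}B,\\
\|(1-\chi)\phi\|_{H^s}&\lesssim\la t\ra^{-2}A+\la t\ra^{-1}B.
\end{align*}
We apply \eqref{disp} to the first piece and Sobolev's lemma to the second. Since $v=-\omega^{-1}\operatorname{Im}(e^{-it\omega}\phi)$ and $\omega^{-1}$ is bounded on $L^\infty$, we get $|v|\lesssim\la t\ra^{-3/2}A+\la t\ra^{-1}B$.

\emph{Case 2} ($|x|\ge3\la t\ra$). Let $R\ge\la t\ra$ and $r=|x|$. Let $\zeta$ be a cutoff at scale $R$ which vanishes for $r\le R$ and equals $1$ for $r\ge2R$. As in \cite{MS}, we use $r^{-1}\sum x_k\Omega_{0k}=r\partial_t+t\partial_r$. On the support of $\zeta$, it lets us replace $\partial_t$ by $-(t/r)\partial_r$, up to $O(R^{-1})$ times boosts. Multiplying the equation by $\zeta^2v$ and integrating by parts, we obtain, modulo $O(A^2/R)$,
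$$\int\zeta^2(v^2+|\partial_xv|^2)\equiv-\int\zeta^2v\,\partial_t^2v\equiv-\int\zeta^2\frac tr\,\partial_rv\,\partial_tv\equiv\int\zeta^2\frac{t^2}{r^2}(\partial_rv)^2.$$
Since $|t|\le r$ here, $\|\zeta v\|_{L^2}\lesssim R^{-1/2}A$. The same bound holds for $\Gamma^\alpha v$, $|\alpha|\le n$. Choosing $2R=|x|-1$ and using \eqref{wsob}, we get $|x|^{n/2}|v(t,x)|\lesssim A$.
\end{proof}

\section{Linear decay estimates for the AdS soliton}

We begin with the elliptic theory of the base. Let $\|\cdot\|_Y$ and $(\cdot,\cdot)$ be the norm and inner product of $L^2(Y)$. On symmetric tensors we use \eqref{inner}, which is equivalent to the standard inner product. Let
$$\|u\|_{\cH^j}=\sum_{i\le j}\|(z\nabla)^iu\|_Y.$$
The energy space $z\cH^1$ consists of the $u$ with $u/z,\nabla u\in L^2(Y)$. Cutting off at $z\sim\delta$ and letting $\delta\to0$ shows that $C_0^\infty(Y)$ is dense in it.

\begin{lemma}\label{ell}
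For $j\ge0$,
\begin{align}
\|u/z\|_{\cH^{j+2}}&\lesssim\|zLu\|_{\cH^j}+\|u/z\|_Y,\label{ellreg}\\
|u(y)|&\lesssim z^{(n-1)/2}\|u\|_{\cH^{\ell+2}}\le z\|u\|_{\cH^{\ell+2}}.\label{sobY}
\end{align}
Estimate \eqref{ellreg} also holds for $L_1$.
\end{lemma}

\begin{proof}
Cover $Y$ by balls whose radii are a small multiple of the value of $z$ at their centers and whose doubles have bounded overlap. After a ball is rescaled to unit size, $z^2L$ is uniformly elliptic with uniformly smooth coefficients, because $z^2V$ is smooth. Summing the squares of the interior estimates gives \eqref{ellreg}. Each ball has weighted measure comparable to $z^{\ell+2-m}=z^{1-n}$, so Sobolev's lemma gives \eqref{sobY}.
\end{proof}

Let $Q(u)=\|\nabla u\|_Y^2-(Vu,u)$, and let $Q_1$ be the corresponding form for $L_1$. The next proposition says that there are no zero or negative modes.

\begin{proposition}\label{coercive}
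For $u,\xi\in z\cH^1$,
\begin{equation}\label{coer}
Q(u)\approx\|u/z\|_{\cH^1}^2,\qquad Q_1(\xi)\approx\|\xi/z\|_{\cH^1}^2,\qquad Q_1(\xi)\ge\tfrac94\|\xi/z\|_Y^2.
\end{equation}
\end{proposition}

\begin{proof}
We have $z^m\dv(z^{-m}X)=-(m+1)z^{-2}$. Expanding $\|\nabla u-sX\otimes u\|_Y^2\ge0$ and integrating by parts gives, for every real $s$, the Hardy inequality
\begin{equation}\label{hardy}
\|\nabla u\|_Y^2\ge\int_Yz^{-2}\bigl(s(m+1-s)f+s(m+1)(1-f)\bigr)\la u,u\ra.
\end{equation}
It holds for vector fields as well. The choice $s=(m+1)/2$ yields
$$\|\nabla u\|_Y\ge\tfrac{m+1}2\|u/z\|_Y.$$
Since $\frac14(m+1)^2-m=\frac14(m-1)^2\ge\frac94$, the claims for $Q_1$ follow.

Next, take $s=m-\frac32$. Then $s>m-2$, and $s(m+1-s)=\frac52(m-\frac32)>2(m-1)$ because $m\ge4$. Comparing \eqref{hardy} with \eqref{Vbound}, we get $(Vu,u)\le(1-c)\|\nabla u\|_Y^2$ for some $c>0$. This gives the lower bound for $Q$. The upper bound holds since $|V|\lesssim z^{-2}$.
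\end{proof}

The embedding $z\cH^1\subset L^2(Y)$ is compact, by Rellich's theorem and the bound $\|u\|_{L^2(z<\delta)}\le\delta\|u/z\|_Y$. Hence $L^2(Y)$ has an orthonormal basis of tensors $e_j\in z\cH^1$ with
$$Le_j=\lambda_j^2e_j,\qquad0<\lambda_1\le\lambda_2\le\cdots.$$
By \eqref{ellreg}, $e_j\in z\cH^k$ for all $k$. By density, if $u\in z\cH^1$ and $Lu\in L^2(Y)$, then $(Lu,v)=Q(u,v)$ for all $v\in z\cH^1$. In particular, $(Lu,e_j)=\lambda_j^2(u,e_j)$.

The gauge vector field will at first be known only to lie in $\cH^k$. We place it in the energy space by an argument familiar from the theory of inverse square potentials.

\begin{lemma}\label{upgrade}
If $\xi\in\cH^1$ and $L_1\xi\in L^2(Y)$, then $\|\xi/z\|_{\cH^2}\lesssim\|L_1\xi\|_Y$.
\end{lemma}

\begin{proof}
Let $\chi=z/(z+\delta)$. Then $\chi\xi\in z\cH^1$, $|\nabla\chi|\le\chi/z$, and
$$Q_1(\chi\xi)=(L_1\xi,\chi^2\xi)+\bigl\||\nabla\chi|\,\xi\bigr\|_Y^2.$$
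Indeed, this identity holds when $\chi$ is multiplied by a cutoff vanishing near $z=0$. The gradient of the product stays bounded as the cutoff is removed, so dominated convergence applies. By \eqref{coer}, we get $\frac54\|\chi\xi/z\|_Y\le\|L_1\xi\|_Y$. Now let $\delta\to0$ and use \eqref{ellreg}.
\end{proof}

As in \cite{MS}, the equation controls derivatives in the base. For fixed $(t,x)$, let $\|u\|_{Y,k}$ be the $L^2(Y)$ norm of $|u|_k$. Note that each $\Gamma$ commutes with $P$ and $P_1$.

\begin{lemma}
For $u\in\cS$ and $k\ge1$,
\begin{equation}\label{ell2}
\|u'\|_{Y,k}\lesssim\sum_{|\alpha|\le k}\|(\Gamma^\alpha u)'\|_Y+\|Pu\|_{Y,k-1}.
\end{equation}
The same holds for less regular $u$, for almost every $(t,x)$ at which the right side is finite.
\end{lemma}

\begin{proof}
The left side is comparable to $\sum_{j\le k}I_j$, where
$$I_j=\sum_{|\alpha|\le k-j}\bigl(\|\partial\Gamma^\alpha u\|_{\cH^j}+\|\Gamma^\alpha u/z\|_{\cH^{j+1}}\bigr).$$
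Let $j\ge1$. The first summand is $\lesssim\|\partial\Gamma^\alpha u/z\|_{\cH^j}\lesssim I_{j-1}$. For the second, we use \eqref{ellreg} and $L\Gamma^\alpha u=\Gamma^\alpha Pu-\Box\Gamma^\alpha u$. Thus $I_j\lesssim I_{j-1}+\|Pu\|_{Y,k-1}$, and \eqref{ell2} follows.
\end{proof}

We can now prove the main decay estimate.

\begin{proposition}\label{maindecay}
Let $p=3n+\ell+10$. For $u\in\cS$ and $k\ge0$,
\begin{equation}\label{decay}
z^{-1}\rho^{3/2}|u'(t,x,y)|_k\lesssim\|u'(t)\|_{k+p}+\la t\ra^{1/2}\|\rho Pu(t)\|_{k+p}.
\end{equation}
\end{proposition}

\begin{proof}
Let $F=Pu$. We may assume that the right side is finite. By \eqref{coer},
$$\|u/z\|_{\cH^1}^2\lesssim(Lu,u)=(F-\Box u,u).$$
Applying this to $\Gamma^\alpha u$ and using \eqref{sobY} and \eqref{ell2}, we get
\begin{equation}\label{step1}
z^{-1}|u'|_k\lesssim\sum_{|\alpha|\le k+\ell+4}\|\Gamma^\alpha u\|_Y+\|F\|_{Y,k+\ell+2}.
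\end{equation}
Since $\rho^{1/2}\lesssim\la t\ra^{1/2}\la x\ra^{(n-1)/2}$, \eqref{wsob} gives
\begin{equation}\label{step2}
\rho^{3/2}\|F\|_{Y,i}\lesssim\la t\ra^{1/2}\|\rho F(t)\|_{i+n},\qquad i\ge0.
\end{equation}
This handles the last term of \eqref{step1}.

For the other terms, we expand. Let $u_j=(u,e_j)$ and $F_j=(F,e_j)$, so that $(\Box+\lambda_j^2)u_j=F_j$. Iterating $u_j=\lambda_j^{-2}(F_j-\Box u_j)$ gives
$$u_j=\lambda_j^{-2n}(-\Box)^nu_j+\sum_{i<n}\lambda_j^{-2i-2}(-\Box)^iF_j.$$
We apply \eqref{kgdecay} to $\Box^nu_j$. The factor $\lambda_j^{-2n}$ absorbs the loss $\lambda_j^{n/2}$. Squaring, summing in $j$ by Plancherel's theorem, and using \eqref{step2}, we obtain
$$\rho^{3/2}\|u\|_Y\lesssim\|u(t)\|_{3n+6}+\la t\ra^{1/2}\|\rho F(t)\|_{3n+6}.$$
Applying this to each $\Gamma^\alpha u$ in \eqref{step1} finishes the proof.
\end{proof}

\section{Energy estimates}

Let $A^{IJ}$ be a real symmetric tensor with $|A|_1$ bounded and $|A|\le c_0$, where $c_0$ is a small fixed constant. We set $\gamma=zA$ and $\gamma D^2=\gamma^{IJ}D_ID_J$.

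\begin{proposition}\label{energyprop}
Suppose that $(P-\gamma D^2)u=F$ and that $\|u'\|_1$ is bounded on $[t_1,t_2]$. Then
\begin{equation}\label{energy}
\|u'(t_2)\|\lesssim\Bigl(\|u'(t_1)\|+\int_{t_1}^{t_2}\|F\|\,dt\Bigr)\exp\Bigl(C\int_{t_1}^{t_2}\sup_{x,y}|A|_1\,dt\Bigr).
\end{equation}
The same holds for $P_1$.
\end{proposition}

\begin{proof}
Let
$$\mathcal E(t)=\|\partial u\|^2+\int_{\R^n}Q(u)\,dx+\int_{\R^n\times Y}\bigl(\gamma^{IJ}\la D_Iu,D_Ju\ra-2\gamma^{0J}\la D_Ju,\partial_tu\ra\bigr),$$
with all terms computed using \eqref{inner}. By \eqref{coer}, $\mathcal E\approx\|u'\|^2$. We pair the equation with $\partial_tu$ and use $(Lu,\partial_tu)=Q(u,\partial_tu)$ and
$$-\gamma^{IJ}\la D_ID_Ju,\partial_tu\ra=\tfrac12\partial_t\bigl(\gamma^{IJ}\la D_Iu,D_Ju\ra\bigr)-D_I\bigl(\gamma^{IJ}\la D_Ju,\partial_tu\ra\bigr)+O(|D\gamma||Du|^2).$$
When the divergence is integrated, the weight $z^{-m}$ contributes $O(z^{-1}|\gamma||Du|^2)$. There is no boundary term, since a cutoff at $z\sim\delta$ causes an error $O(\int_{z\lesssim\delta}|Du|^2)$. As $|D\gamma|+z^{-1}|\gamma|\lesssim|A|_1$, we obtain
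$$|\partial_t\mathcal E|\lesssim\|F\|\mathcal E^{1/2}+\sup|A|_1\,\mathcal E.$$
Gronwall's inequality gives \eqref{energy}.
\end{proof}

\begin{lemma}\label{existence}
On $t\le T$, let $A$ and $F$ be smooth, with $|A|_k$ and $\|F\|_k$ bounded for every $k$. Suppose that $F$ vanishes for $t\le t_0$ and for large $|x|$. Then $(P-\gamma D^2)u=F$ has a solution $u\in\cS$ on $t\le T$ which vanishes for $t\le t_0$ and for large $|x|$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the span of $e_1,\dots,e_J$. The equation $\Pi(P-\gamma D^2)u_J=\Pi F$ for $u_J=\Pi u_J$ is a second order system on $\R^{1+n}$ with smooth coefficients. Its principal coefficients are symmetric matrices within $O(c_0)$ of those of $\Box$. It therefore has a smooth solution vanishing for $t\le t_0$, with propagation speed at most $2$.

The constants below may depend on $A$, $F$, and $T$, but not on $J$. Since $L$ commutes with $\Pi$,
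$$L\partial^\beta u_J=\Pi\partial^\beta(F+\gamma D^2u_J)-\Box\partial^\beta u_J.$$
We use \eqref{ellreg}, absorb the term $A\,z\nabla^2\partial^\beta u_J$ by the smallness of $c_0$, and induct on $|\beta|$. This gives
\begin{equation}\label{galerkin}
\|L\partial^\beta u_J\|+\|zD^2\partial^\beta u_J\|\lesssim1+\sum_{|\alpha|\le|\beta|+1}\|(\partial^\alpha u_J)'\|.
\end{equation}
The proof of \eqref{energy} applies to $\partial^\alpha u_J$, because its time derivative lies in the range of $\Pi$. The commutator $[\partial^\alpha,\gamma D^2]u_J$ is controlled by \eqref{galerkin} with $|\beta|<|\alpha|$. By Gronwall's inequality, all of these norms are bounded independently of $J$.

A weak limit $u$ solves the equation, and $\partial^\alpha u\in L^\infty_tL^2_x(z\cH^2)$ for all $\alpha$. The proof of \eqref{ellreg} also applies to $L-\gamma\nabla^2$, where $\gamma\nabla^2$ is the part of $\gamma D^2$ with both derivatives on $Y$. Applying it to $\partial^\alpha u$ and inducting on $j$, and for fixed $j$ on $|\alpha|$, we get $\partial^\alpha u\in L^\infty_tL^2_x(z\cH^j)$ for all $j$. Since $u$ has bounded support in $(t,x)$, it lies in $\cS$.
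\end{proof}

For the nonlinear problem, we use the norm
$$[u]=\sup_t\|u(t)\|_N+\sup_{t,x,y}z^{-1}\rho^{3/2}|u|_M,$$
with essential suprema. The lower bound on $N$ ensures that $M+p\le N-1$. Suppose that $[U]$ is small, $\Phi$ is smooth, and $\Phi(y,0)=0$. In each term given by the chain rule, at most one factor carries more than $N/2$ derivatives. Hence
\begin{equation}\label{chain}
|\Phi(y,U)|_k\lesssim|U|_k,\qquad k\le N.
\end{equation}

\begin{proposition}\label{gaugeprop}
Let $g=\bg+h$ with $[h']$ sufficiently small. Suppose that $E(g)=\cK_g\xi$ and that $\|\xi\|_3$ is bounded on $[t_1,t_2]$. Then $\|\xi'(t_2)\|\lesssim\|\xi(t_1)\|_2$, uniformly in $t_1$ and $t_2$.
\end{proposition}

\begin{proof}
Since $|h'|_2\lesssim z$, \eqref{xi} gives $|P_1\xi|_k\lesssim|\xi|_{k+2}$ for $k=0,1$. Therefore $\|L_1\Gamma^\alpha\xi\|\lesssim\|\xi\|_{|\alpha|+2}$ for $|\alpha|\le1$. By Lemma \ref{upgrade},
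$$\|\xi'\|\lesssim\|\xi\|_2,\qquad\|\xi'\|_1\lesssim\|\xi\|_3.$$
We may thus apply Proposition \ref{energyprop} to \eqref{xi}, with $A=\gamma(h)/z$. Both $|A|_1$ and the coefficient $\Phi$ in \eqref{xi} are $O(\la t\ra^{-3/2})$, so Gronwall's inequality finishes the proof.
\end{proof}

\section{Global existence}

We shall reduce both theorems to a problem with vanishing data,
\begin{equation}\label{model}
\begin{cases}
Pw=zA^{IJ}(y,b,w')D_ID_Jw+q(y,b,w')\,w'+S,\\
w=0,\qquad t<t_0.
\end{cases}
\end{equation}
Here $b$ and $S$ are given fields on $\R\times\R^n\times Y$. The functions $A$ and $q$ are fixed and smooth, and they vanish when $(b,w')=0$.

\begin{proposition}\label{global}
Suppose that $[b]\le\eps$, that $S=0$ for $t<t_0$, and that $\|\rho S(t)\|_N\le\delta\la t\ra^{-1/2}$ with $\delta\le\eps$. If $\eps$ is sufficiently small, then \eqref{model} has a global solution with
\begin{equation}\label{wbound}
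[w']\lesssim\delta,\qquad\|w'(t)\|_N\lesssim\delta\int_{-\infty}^t\la s\ra^{-3/2}\,ds.
\end{equation}
The constants and the smallness condition do not depend on $t_0$.
\end{proposition}

\begin{proof}
It suffices to work on $t\le T$ and to prove bounds independent of $T$. We may also assume that $b$ and $S$ are smooth and compactly supported in $(x,y)$. Indeed, cutting off at large $|x|$ and small $z$ and then mollifying changes the hypotheses by a fixed factor, and $t_0$ by an arbitrarily small amount. The bounds \eqref{wbound} let us pass to a limit in $C^2_{\mathrm{loc}}$.

Let $w_0=0$. Given $w_{k-1}$, put $U=(b,w_{k-1}')$ and $\gamma=zA(y,U)$. We use Lemma \ref{existence} to solve
$$(P-\gamma D^2)w_k=q(y,U)w_{k-1}'+S.$$
Then $\mathcal M_k=[w_k']$, taken over $t\le T$, is finite. Assume that $\eps+\mathcal M_{k-1}$ is small, and set
$$\Theta=\delta+(\eps+\mathcal M_{k-1})(\mathcal M_{k-1}+\mathcal M_k).$$

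For $|\alpha|\le N$, the commutator $[\Gamma^\alpha,\gamma D^2]w_k$ is a sum of terms $(\Gamma^\beta A)\,zD^2\Gamma^{\sigma}w_k$ with $|\beta|+|\sigma|\le N$ and $|\sigma|\le N-1$. The second factor is $O(|w_k'|_{|\sigma|+1})$, and either $|\beta|\le M$ or $|\sigma|+1\le M$. By \eqref{chain}, it follows that
\begin{multline*}
\sum_{|\alpha|\le N}|(P-\gamma D^2)\Gamma^\alpha w_k|+|Pw_k|_{N-1}\\
\lesssim|U|_M\bigl(|w_k'|_N+|w_{k-1}'|_N\bigr)+|U|_N\bigl(|w_k'|_M+|w_{k-1}'|_M\bigr)+|S|_N.
\end{multline*}
Each product has one factor that decays like $\rho^{-3/2}$ and one that is bounded in $L^2$. Therefore
\begin{equation}\label{sources}
\la t\ra^{3/2}\sum_{|\alpha|\le N}\|(P-\gamma D^2)\Gamma^\alpha w_k\|+\la t\ra^{1/2}\|\rho Pw_k\|_{N-1}\lesssim\Theta.
\end{equation}
Since $|A|_1\lesssim\la t\ra^{-3/2}$, the exponential in \eqref{energy} is bounded. By \eqref{energy}, \eqref{ell2}, and \eqref{sources},
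\begin{equation}\label{high}
\|w_k'(t)\|_N\lesssim\Theta\int_{-\infty}^t\la s\ra^{-3/2}ds+\Theta\la t\ra^{-3/2}\lesssim\Theta\int_{-\infty}^t\la s\ra^{-3/2}ds.
\end{equation}
As $M+p\le N-1$, \eqref{decay} then gives $z^{-1}\rho^{3/2}|w_k'|_M\lesssim\Theta$. Thus $\mathcal M_k\le C_1\Theta$ for a uniform constant $C_1$. For small $\eps$, induction yields $\mathcal M_k\le4C_1\delta$ for all $k$.

Subtracting consecutive equations and using $|zD^2w_{k-1}|\lesssim\eps\rho^{-3/2}$, we find
$$|(P-\gamma D^2)(w_k-w_{k-1})|\lesssim\eps\la t\ra^{-3/2}|(w_{k-1}-w_{k-2})'|.$$
By \eqref{energy}, $w_k'$ converges in $L^\infty_tL^2$. The limit solves \eqref{model}, and it satisfies \eqref{wbound} by \eqref{high} and the bound for $\mathcal M_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $v=\eta h_0$ and $W_0=\eta W(g_0)$. For $g=\bg+h$, define
$$\mathcal R(h)=2\bigl(E(g)-\cK_g(W(g)-W_0)\bigr)=Ph-\cN(h)+2\cK_gW_0.$$
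We shall solve
\begin{equation}\label{wequation}
\mathcal R(v+w)-\mathcal R(v)=S:=-\mathbf 1_{t>0}\mathcal R(v),\qquad w=0\ \text{ for }t<0.
\end{equation}
Note that $\gamma(h)/z$ is a smooth function of $(y,h/z)$, and that $(\cK_{\bg+v+w}-\cK_{\bg+v})W_0$ is bilinear in $w'$ and $W_0'$ with smooth coefficients. By \eqref{N}, equation \eqref{wequation} therefore has the form \eqref{model}, with $b=(v',zD^2v,W_0')$.

We check the hypotheses of Proposition \ref{global}. Each boost that falls on $\eta$ costs one power of $\la x\ra$. Hence \eqref{small} gives $\|\la x\ra b\|_N\lesssim\eps$. Since $b$ vanishes for $|t|\ge1$, \eqref{wsob} and \eqref{sobY} give $[b]\lesssim\eps$. Next, by \eqref{red},
$$Pv=\eta\bigl(2E(g_0)-2\cK_{g_0}W(g_0)+\cN(h_0)\bigr)+[\partial_t^2,\eta]h_0.$$
It follows that $\|\la x\ra\mathcal R(v)\|_N\lesssim\eps$. For $|t|\le1/2$ we have $\mathcal R(v)=2E(g_0)$. By \eqref{compat}, $Z^\alpha S=-\mathbf 1_{t>0}Z^\alpha\mathcal R(v)$ for $|\alpha|\le N$. Since $S$ is supported in $0\le t\le1$, we get $\|\rho S\|_N\lesssim\eps\la t\ra^{-1/2}$.

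We thus obtain a solution $w_+$ of \eqref{wequation} with $[w_+']\lesssim\eps$. Let $g=\bg+v+w_+$ and $\xi=W(g)-W_0$. Then $\|\xi\|_3\lesssim\eps$, $\xi=0$ for $-1/2\le t\le0$, and $E(g)=\cK_g\xi$ for $t\ge0$. By Proposition \ref{gaugeprop}, $\xi=0$ and $E(g)=0$ for $t\ge0$. Reversing time gives $w_-$, supported in $t\le0$. Then $h=v+w_++w_-$ gives a global solution of \eqref{einstein} with the required data and gauge, and \eqref{bounds} holds.

Suppose that $\tilde h$ is another such solution. Then $\mathcal R(h)=\mathcal R(\tilde h)=0$, so
$$|(P-\gamma(h)D^2)(h-\tilde h)|\lesssim|(h-\tilde h)'|.$$
By \eqref{energy} and Gronwall's inequality, $h=\tilde h$. If $G_0$ is a solution, this argument applies on $|t|\le1/2$ with $\tilde h=h_0$.

For completeness, consider a future directed causal geodesic with affine parameter $s$ and momentum covector $\pi$. It is an orbit of the Hamiltonian $\frac12z^2g^{IJ}\pi_I\pi_J$. Let $e=-\pi_0$. As $h$ is small and $\pi$ is causal, $|\pi|\approx e$ and $dt/ds\approx z^2e$. Also,
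$$|de/ds|\lesssim z^2|\partial_th|e^2.$$
Hence $|de/dt|\lesssim\eps\la t\ra^{-3/2}e$, and $|\pi|$ is bounded along the geodesic. Its velocity is then $O(z^2)$, so $t$, $x$, and $1/z$ remain bounded when $s$ does. The orbit stays in a compact set for bounded $s$ and is therefore complete.
\end{proof}

For $|t|\ge1$, we have $Ph=\cN(h)$ and $\|\cN(h)\|\lesssim\eps^2|t|^{-3/2}$. The linear flow preserves the energy. Duhamel's principle thus gives finite energy solutions of $Pv_\pm=0$ with $\|(h-v_\pm)'(t)\|\lesssim\eps^2|t|^{-1/2}$ as $t\to\pm\infty$. This is the scattering claimed in the introduction.

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{reduced}, the hypotheses say that $Pv=0$ and $\cB v=0$. Let $b=(v',zD^2v)$. By \eqref{energy}, \eqref{ell2}, and \eqref{decay}, $[b]\lesssim\eps$. Hence $\|\rho\,\cN(v)\|_N\lesssim\eps^2\la t\ra^{-1/2}$.

For $T\ge1$, the functions $Z^\alpha(\eta(\rho/T))$ are bounded uniformly in $T$ and vanish for $t\le-T$. Proposition \ref{global}, with $\delta=C\eps^2$ and $t_0=-T$, gives solutions of
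$$Pw=\cN(v+w)-\cN(v)+\eta(\rho/T)\cN(v).$$
Let $T\to\infty$ along a subsequence. The limit $h=v+w$ satisfies $Ph=\cN(h)$, \eqref{bounds}, and \eqref{waveop}. By \eqref{red}, $E(g)=\cK_gW(g)$.

Since $\cB v=0$, $W(g)$ is the sum of $\cB w$ and terms that are at least quadratic in $h'$. Therefore $\|W(g)(t)\|_2\to0$ as $t\to-\infty$. Letting $t_1\to-\infty$ in Proposition \ref{gaugeprop} shows that $W(g)=0$, and so $E(g)=0$.

We prove the weighted bounds for $|t|\le1$ by induction on $k$. The case $k=0$ is contained in \eqref{bounds}. Let $k\ge1$ and $u=\Gamma^\alpha h$ with $|\alpha|\le N-k$. From $x_i\partial_t=\Omega_{0i}-t\partial_i$, \eqref{N}, and \eqref{bounds}, we get
$$\la x\ra^k\bigl(|\partial_tu|+|\partial_t^2u|+|Ph|_{N-k}\bigr)\lesssim\la x\ra^{k-1}|h'|_{N-k+1}.$$
The right side is $O(\eps)$ in $L^2$ by the inductive hypothesis. Thus $\|\la x\ra^k(L-\Delta_x)u\|\lesssim\eps$. We pair $(L-\Delta_x)u$ with $\min(\la x\ra,R)^{2k}u$, use \eqref{coer}, and let $R\to\infty$. This gives
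$$\|\la x\ra^ku'\|\lesssim\eps+\|\la x\ra^{k-1}u\|\lesssim\eps.$$
Now \eqref{ell2} completes the induction.
\end{proof}

We close with examples of fields $v$ for Theorem \ref{thm2}. Let $\varphi\in z\cH^1$ be any scalar eigenfunction, $-\Delta_Y\varphi=\lambda^2\varphi$. Let $H$ be a nonzero trace-free, divergence-free symmetric tensor on $\R^{1+n}$ which solves $(\Box+\lambda^2)H=0$ and has Schwartz data. One obtains such $H$ by prescribing a smooth, compactly supported, transverse and traceless Fourier amplitude on the mass hyperboloid. Then $v=\varphi H$ lies in $\cS$ and satisfies $Vv=0$, $Pv=0$, and $\cB v=0$.

These fields are not pure gauge. If $v=\cK\xi$, then restricting to a point $y$ with $\varphi(y)\ne0$ shows that $H$ is a Lie derivative of the Minkowski metric plus a pure trace term. Its linearized Weyl tensor would then vanish. But the double divergence of that tensor is a nonzero multiple of $\Box^2H=\lambda^4H$.

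\begin{thebibliography}{99}

\bibitem{ABWY} L. Andersson, P. Blue, Z. Wyatt, and S.-T. Yau, \emph{Global stability of spacetimes with supersymmetric compactifications}, Anal. PDE 16 (2023), 2079--2107.

\bibitem{BR} P. Bizo\'n and A. Rostworowski, \emph{Weakly turbulent instability of anti-de Sitter spacetime}, Phys. Rev. Lett. 107 (2011), 031102.

\bibitem{BH} S. Brendle and P.-K. Hung, \emph{Systolic inequalities and the Horowitz--Myers conjecture}, arXiv:2406.04283.

\bibitem{BMT} R. Brower, S. Mathur, and C.-I Tan, \emph{Glueball spectrum for QCD from AdS supergravity duality}, Nucl. Phys. B 587 (2000), 249--276.

\bibitem{CM} N. Constable and R. Myers, \emph{Spin-two glueballs, positive energy theorems and the AdS/CFT correspondence}, JHEP 10 (1999), 037.

\bibitem{CLT} B. Craps, E. J. Lindgren, and A. Taliotis, \emph{Holographic thermalization in a top-down confining model}, JHEP 12 (2015), 116.

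\bibitem{DH} M. Dafermos and G. Holzegel, \emph{Dynamic instability of solitons in $4+1$ dimensional gravity with negative cosmological constant}, manuscript, 2006.

\bibitem{DHMS} \'O. Dias, G. Horowitz, D. Marolf, and J. Santos, \emph{On the nonlinear stability of asymptotically anti-de Sitter solutions}, Class. Quantum Grav. 29 (2012), 235019.

\bibitem{EK} A. Enciso and N. Kamran, \emph{Lorentzian Einstein metrics with prescribed conformal infinity}, J. Differential Geom. 112 (2019), 505--554.

\bibitem{F} H. Friedrich, \emph{Einstein equations and conformal structure: existence of anti-de Sitter-type space-times}, J. Geom. Phys. 17 (1995), 125--184.

\bibitem{GIM} M. Garbiso, T. Ishii, and K. Murata, \emph{Resonating AdS soliton}, JHEP 08 (2020), 136.

\bibitem{G} V. Georgiev, \emph{Decay estimates for the Klein-Gordon equation}, Comm. Partial Differential Equations 17 (1992), 1111--1139.

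\bibitem{HN} N. Hayashi and P. Naumkin, \emph{The initial value problem for the cubic nonlinear Klein-Gordon equation}, Z. Angew. Math. Phys. 59 (2008), 1002--1028.

\bibitem{HS} G. Holzegel and J. Smulevici, \emph{Stability of Schwarzschild-AdS for the spherically symmetric Einstein-Klein-Gordon system}, Comm. Math. Phys. 317 (2013), 205--251.

\bibitem{H} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{HM} G. Horowitz and R. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D 59 (1998), 026005.

\bibitem{HSW} C. Huneau, A. Stingo, and Z. Wyatt, \emph{The global stability of the Kaluza--Klein spacetime}, arXiv:2307.15267.

\bibitem{KM} C. Kehle and G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes}, arXiv:2604.12118.

\bibitem{LR} P. Lesky and R. Racke, \emph{Nonlinear wave equations in infinite waveguides}, Comm. Partial Differential Equations 28 (2003), 1265--1301.

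\bibitem{Lim} C. S. Lim, T. Nagasawa, S. Ohya, K. Sakamoto, and M. Sakamoto, \emph{Gauge-fixing and residual symmetries in gauge/gravity theories with extra dimensions}, Phys. Rev. D 77 (2008), 065009.

\bibitem{MSS} J. Metcalfe, C. Sogge, and A. Stewart, \emph{Nonlinear hyperbolic equations in infinite homogeneous waveguides}, Comm. Partial Differential Equations 30 (2005), 643--661.

\bibitem{MS} J. Metcalfe and A. Stewart, \emph{Almost global existence for quasilinear wave equations in waveguides with Neumann boundary conditions}, Trans. Amer. Math. Soc. 360 (2008), 171--188.

\bibitem{Mo} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein--massless Vlasov system}, Invent. Math. 231 (2023), 467--672.

\bibitem{W} E. Witten, \emph{Anti-de Sitter space, thermal phase transition, and confinement in gauge theories}, Adv. Theor. Math. Phys. 2 (1998), 505--532.

\end{thebibliography}

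\end{document}
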